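\documentclass[12pt,leqno,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,titlesec,hyperref}

\renewcommand\thesubsection{\thesection.\Alph{subsection}}
\titleformat{\subsection}[runin]{\bfseries}{\thesubsection}{0.3em}{}[]

\newtheorem{mainthm}{Theorem}
\newtheorem*{conj}{Conjecture}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{hyp}[thm]{Hypothesis}
\numberwithin{equation}{section}

\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\bl}{\operatorname{bl}}
\newcommand{\cor}{}
\let\cor\relax
\newcommand{\cores}{\operatorname{cores}}
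\newcommand{\rO}{\operatorname{O}}
\newcommand{\K}{\mathbb K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\fm}{\mathfrak m}
\newcommand{\sk}{\mathsf k}
\newcommand{\sm}{\mathsf m}
\newcommand{\sw}{\mathsf w}

\begin{document}

\title{On the reduction of Dade's conjecture\\ to almost simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that Dade's projective conjecture holds for a finite group as soon as it holds for the almost simple groups involved in it. No equivariant bijection and no cohomological condition is required. As a consequence, the conjecture holds at every prime $\ell\ge5$ for the finite groups whose composition factors have abelian Sylow $\ell$-subgroups. We also show that for odd $\ell$ it suffices to prove the conjecture modulo $2$, and we relate it to a congruence for surface groups.
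\end{abstract}

\section{Introduction}

Dade's projective conjecture refines Alperin's weight conjecture by keeping track of the $\ell$-parts of all character degrees. Let $\ell$ be a prime, $G$ a finite group, $Z$ a central subgroup of $G$ and $\lambda\in\Irr(Z)$. For $Z\le H\le G$ and $\chi\in\Irr(H\mid\lambda)$, define $d(\chi)$ by $\ell^{d(\chi)}=(|H:Z|/\chi(1))_\ell$. For an $\ell$-block $B$ of $G$ we put
$$\sk(H,B)=\sum_\chi y^{d(\chi)}\in\mathbb Z[y],$$
where $\chi$ runs over the characters in $\Irr(H\mid\lambda)$ such that $\bl(\chi)^G$ is defined and equals $B$. Let
$$\delta(G,B)=\sum_C(-1)^{|C|}\,\sk(G_C,B).$$
Here $C$ runs over the $G$-classes of chains of non-trivial $\ell$-subgroups of $G/Z$, including the empty chain, $|C|$ is the number of terms of $C$, and $G_C$ is its stabilizer. The following is the projective conjecture of \cite{Da94}.

\begin{conj}[Dade]
If the defect groups of $B$ are not contained in $Z$, then $\delta(G,B)=0$.
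\end{conj}

We say that \emph{Dade's conjecture holds for a finite group $\bar G$} if it holds for all $(G,Z,\lambda,B)$ with $G/Z\cong\bar G$. Thus all central extensions are included.

Robinson \cite{Ro00} proved the conjecture for $\ell$-solvable groups. Eaton and Robinson \cite{ER02} showed that the components of a minimal counterexample are permuted transitively. The reduction to simple groups, announced by Dade \cite{Da97}, was achieved by Sp\"ath \cite{Sp17}. It asks that simple groups satisfy the much stronger Character Triple Conjecture, which requires equivariant bijections inducing block isomorphisms of character triples. It is not known whether this follows from Dade's conjecture. Puig's reduction of Alperin's conjecture \cite{Pu10} also goes through a stronger statement. The cost of such inductive conditions is visible in the work of Feng, Li and Zhang \cite{FLZ21,FLZ23} on weights in type $\mathsf A$.

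The blockwise Alperin weight conjecture has recently been proved for all finite groups \cite{OAI26}. Dade's conjecture remains open, and we do not prove it here. Our main result is that the conjecture reduces to itself, so that the condition to be checked is both necessary and sufficient. We call a group $H$ \emph{$\ell$-small} if $H/\rO_\ell(H)$ is abelian and can be generated by two elements.

\begin{mainthm}\label{main}
Let $\bar G$ be a finite group. If Dade's conjecture holds for every almost simple group involved in $\bar G$, then it holds for $\bar G$.

More precisely, suppose that the conjecture fails for $\bar G$ and holds for all smaller groups involved in $\bar G$. Then $\bar G$ is almost simple, and its quotient by the socle has a normal $\ell'$-subgroup with $\ell$-small factor group.
\end{mainthm}

As the hypothesis is purely numerical, it can be combined with the numerical theorem of \cite{OAI26}. This gives the following unconditional result, in which the defect groups may be arbitrary.

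\begin{mainthm}\label{abelian}
Let $\ell\ge5$. Dade's conjecture holds for every finite group whose composition factors have abelian Sylow $\ell$-subgroups.
\end{mainthm}

The conjecture is also equivalent to an apparently much weaker congruence.

\begin{mainthm}\label{modr}
Let $r\ne\ell$ be a prime. If $\delta(G,B)\equiv0\pmod r$ for all $(G,Z,\lambda,B)$ as in the conjecture, then Dade's conjecture holds for all finite groups.
\end{mainthm}

Let $\pi_{g+1}$ be the fundamental group of a closed orientable surface of genus $g+1$. We say that a finite group $A$ has \emph{property $(\mathrm S_\ell)$} if the number of epimorphisms $\pi_{g+1}\to A$ is divisible by $s$ whenever $s$ is a prime not dividing $|A|$ and $r^{2g}\equiv1\pmod s$ for all primes $r\neq\ell$ dividing $|A|$.

\begin{mainthm}\label{surface}
\begin{enumerate}[\rm(i)]
\item If $A$ is not $\ell$-small and Dade's conjecture holds for all groups involved in $A$, then $A$ has property $(\mathrm S_\ell)$.
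\item If every subgroup of $G$ which is not $\ell$-small has property $(\mathrm S_\ell)$, then $G$ satisfies the block-free form of Dade's ordinary conjecture. That is, for $Z=1$ the polynomial $\sum_B\delta(G,B)$ is constant.
\end{enumerate}
\end{mainthm}

The idea of the proof of Theorem \ref{main} is as follows. If the quotient $G/N$ satisfies Dade's conjecture, then its character defects can be read off from certain homomorphisms $\pi_{g+1}\to G/N$ with $\ell$-small image. Hence $\delta(G,B)$ depends only on the fixed points of $\ell$-small groups on the characters of local subgroups of $N$, weighted by Clifford classes. These weighted numbers are multiplicative for tensor induction. Conversely, they can be recovered from the values of $\delta$ on subgroups and their central extensions.

The counting formula behind this is a variant of the Frobenius--Mednykh formula, in the twisted and relative forms found in \cite{DW90,Tu09}. The homomorphisms that we count imitate the presentation of the Galois group of a local field \cite{JW82}; for $\ell$-groups compare \cite{Ya95}. The passage to chains in a normal subgroup is due to Robinson \cite{Ro02}, and our treatment of blocks rests on Dade's theory \cite{Da73}.

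\vspace{2ex}
Section \ref{chains} collects results on chains, and Section \ref{counting} proves the counting formula. The weighted fixed point numbers are introduced in Section \ref{marks}. Theorem \ref{main} is proved in Section \ref{reduction}, Theorem \ref{abelian} in Section \ref{sec:abelian}, and Theorems \ref{modr} and \ref{surface} in Section \ref{congruences}.

\section{Chains of $\ell$-subgroups}\label{chains}

\subsection{Notation}
For characters and blocks we follow \cite{Na98}. Let $\K$ be an algebraic closure of $\mathbb Q_\ell$, with valuation ring $\cO$ and maximal ideal $\fm$. Blocks are identified with their idempotents. The notation $\sk(H,b)$ and $\delta(G,b)$ is extended additively to sums $b$ of blocks. A block is \emph{non-central} if its defect groups are not contained in $Z$.

For $Z\le N\unlhd G$ let $\Delta(N)$ be the poset of non-trivial $\ell$-subgroups of $N/Z$. For a $G$-stable subposet $X$ of $\Delta(G)$, we define $\delta_X(G,b)$ as $\delta(G,b)$, using only chains in $X$. We write $\delta_N$ for $\delta_{\Delta(N)}$.

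We use two standard facts, see \cite{Th87}. First, for a conjugation-invariant function $f$ on subgroups, the sum $\sum_C(-1)^{|C|}f(G_C)$ over the $G$-classes of chains in a $G$-poset depends only on its $G$-homotopy type. It vanishes if the poset is $G$-contractible. Second, let $J\le G/Z$ have a non-trivial normal $\ell$-subgroup $U\le N/Z$. Then $R\le RU\ge U$ is a contraction of $\Delta(N)^J$, which is equivariant for every group normalizing $J$ and $U$.

Suppose that $N=N_1\cdots N_n$, where the subgroups $N_i\ge Z$ commute with each other and are permuted by $G$, and $N/Z$ is the direct product of the $N_i/Z$. Let $\Pi\subseteq\Delta(N)$ consist of the subgroups $Q_1\times\cdots\times Q_n$ with $Q_i\le N_i/Z$. A chain $C$ in $\Pi$ is determined by its projections $C_i$, which are chains in $\Delta(N_i)$, together with its \emph{pattern}. The pattern is the sequence of non-empty subsets of $\{1,\dots,n\}$ recording which coordinates grow at each step. We have $N_C=\prod_i(N_i)_{C_i}$.

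\begin{lem}\label{shuffle}
We have $\delta_\Pi=\delta_N$. Let $H$ act on $\{1,\dots,n\}$, and let $C_1,\dots,C_n$ be chains whose lengths are constant on $H$-orbits. The sum of $(-1)^{|C|}$, over the chains $C$ in $\Pi$ with these projections and with $H$-invariant pattern, is $\prod_i(-1)^{|C_i|}$, where $i$ runs over representatives of the $H$-orbits.
\end{lem}

\begin{proof}
Sending a subgroup to the product of its projections is a $G$-homotopy equivalence $\Delta(N)\to\Pi$. An invariant pattern is a sequence of non-empty sets of orbits. Attach a variable $x_i$ to each orbit. The signed generating function of these sequences is $(1+\sum_{I\ne\emptyset}\prod_{i\in I}x_i)^{-1}=\prod_i(1+x_i)^{-1}$.
\end{proof}

\subsection{Chains in a normal subgroup}
We recall Robinson's formula \cite{Ro96}. Let $\sigma=(Q_0<\dots<Q_m)$ be a chain of $\ell$-subgroups of $G/Z$, all normal in $Q_m$, where $Q_0=1$ is allowed. Let $\sw(G_\sigma,Q_0,B)$ be the part of $\sk(G_\sigma,B)$ coming from the \emph{$Q_0$-projective} characters. These are the $\chi$ with $d(\chi)=d(\theta)$ for the irreducible constituents $\theta$ of $\chi$ on the preimage of $Q_0$. Put
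$$\sm_Q(G,B)=\sum_{\sigma}(-1)^m\,\sw(G_\sigma,Q,B),\qquad \sm(G,B)=\sum_Q\sm_Q(G,B).$$
The first sum is over the $N_G(Q)$-classes of such chains with $Q_0=Q$, and the second over the $G$-classes of $\ell$-subgroups of $G/Z$.

\begin{thm}[Robinson \cite{Ro04}, Eaton \cite{Ea04}]\label{owc}
\leavevmode
\begin{enumerate}[\rm(i)]
\item $\sm_Q(G,B)=0$ unless the Sylow $\ell$-subgroup of the preimage of $Q$ is $G$-conjugate to a centric radical subgroup of the fusion system of $B$.
\item If Dade's conjecture holds for all groups involved in $G/Z$, then $\sk(G,B)=\sm(G,B)$ for all blocks $B$ of $G$.
\end{enumerate}
\end{thm}

The next result is essentially in \cite{Ro02}. We need it also for groups which are not counterexamples, so we include a proof.

\begin{prop}\label{relative}
Assume that $\rO_\ell(G/Z)=1$ and that Dade's conjecture holds for all smaller groups involved in $G/Z$. If $Z\le N\unlhd G$ and $B$ covers a non-central block of $N$, then $\delta_N(G,B)=\delta(G,B)$.
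\end{prop}

\begin{proof}
We first claim that $\sm_Q(G,B)=0$ if $Q\cap(N/Z)=1$; this uses only the assumption on $B$. Let $D$ be a defect group and $T=D\cap N$, so that $T\not\le Z$. Suppose that $R\le D$ is centric and radical with $R\cap T\le Z$. Choose $t\in T\setminus Z$ which is fixed by $R$ modulo $Z$. Then $t$ normalizes $R$ and acts trivially on $R/Z_\ell$ and on $Z_\ell$. The automorphisms of $R$ in the fusion system with these two properties form a normal $\ell$-subgroup, so they are inner. As $R$ is centric we get $t\in R$, a contradiction. The claim follows from Theorem \ref{owc}(i).

The claim also applies to $G_C$ and $N_C$ for a non-empty chain $C$ in $\Delta(N)$, since all blocks of $N_C$ are non-central. Let $\sm(G_C,B)$ be the sum of the $\sm(G_C,b)$ with $b^G=B$. Then
$$\sum_C(-1)^{|C|}\sm(G_C,B)=\sum_{(\sigma,C)}(-1)^{m+|C|}\,\sw(G_\sigma\cap G_C,Q_0,B).$$
The right hand sum is over the $G$-classes of pairs such that $U=Q_0\cap(N/Z)\ne1$ and $C$ is a chain in $\Delta(N)^{Q_m}$. This poset is $G_\sigma$-contractible via $U$, so the sum vanishes.

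For $C\neq\emptyset$ we have $G_C<G$, and hence $\sk(G_C,B)=\sm(G_C,B)$ by Theorem \ref{owc}(ii). Thus $\delta_N(G,B)=\sk(G,B)-\sm(G,B)$. The same holds with $G$ in place of $N$.
\end{proof}

Finally we recall the structure of a minimal counterexample. The proof in \cite{ER02} uses only central extensions of groups involved in $\bar G$; see also \cite{Sp17}.

\begin{thm}[Eaton--Robinson \cite{ER02}]\label{ER}
Suppose that Dade's conjecture fails for $\bar G$ and holds for all smaller groups involved in $\bar G$. Then there is a counterexample $(G,Z,\lambda,B)$ with $G/Z\cong\bar G$ and $\lambda$ faithful such that:
\begin{enumerate}[\rm(i)]
\item $G/Z$ has a unique minimal normal subgroup $N/Z$, and it is non-abelian;
\item $B$ covers a unique block of every normal subgroup of $G$ containing $Z$;
\item the block of $N$ covered by $B$ is non-central.
\end{enumerate}
\end{thm}

\section{A counting formula for twisted group algebras}\label{counting}

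Let $\cA=\bigoplus_{a\in A}\cA_a$ be a twisted group algebra of a finite group $A$ over $\K$, with class $\alpha\in H^2(A,\K^\times)=\Hom(H_2(A),\K^\times)$. We choose non-zero elements $\hat a\in\cA_a$ with $\hat1=1$. For $\chi\in\Irr(\cA)$ put $\ell^{d(\chi)}=(|A|/\chi(1))_\ell$, and let $\sk(A,\alpha)=\sum_\chi y^{d(\chi)}$.

A homomorphism $\pi_{g+1}\to A$ is a tuple $\rho=(a_0,b_0,\dots,a_g,b_g)$ with $\prod_i[a_i,b_i]=1$. Let $H_\rho$ be its image and $h_\rho\in H_2(H_\rho)$ the image of the fundamental class. Then $\alpha(h_\rho)=\prod_i[\hat a_i,\hat b_i]$, where $[a,b]=aba^{-1}b^{-1}$.

Let $V\unlhd A$ and $\cR=\bigoplus_{v\in V}\cA_v$. For $\theta\in\Irr(\cR)$, with stabilizer $A_\theta$ and central idempotent $e_\theta$, the centralizer of $\cR$ in $\bigoplus_{a\in A_\theta}\cA_ae_\theta$ is a twisted group algebra of $A_\theta/V$. Call its class $\alpha_\theta$. Clifford theory gives
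\begin{equation}\label{clifford}
\sk(A,\alpha)=\sum_{\theta\in\Irr(\cR)/A}y^{d(\theta)}\,\sk(A_\theta/V,\alpha_\theta).
\end{equation}

\begin{lem}\label{lifts}
For $\bar\rho:\pi_{g+1}\to A/V$ we have
$$\sum_{\rho\text{ lifts }\bar\rho}\alpha(h_\rho)=|V|\sum_{\theta}\big(|V|/\theta(1)\big)^{2g}\alpha_\theta(h_{\bar\rho}),$$
where $\theta$ runs over the characters in $\Irr(\cR)$ fixed by $H_{\bar\rho}$.
\end{lem}

\begin{proof}
For $a,b\in A$ put $t(a,b)=\sum_{v,w\in V}[\hat v\hat a,\hat w\hat b]$. Let $E^\theta_{ij}$ be matrix units of $\cR e_\theta$. Schur orthogonality says that $\sum_v\hat v\otimes\hat v^{-1}=\sum_\theta\frac{|V|}{\theta(1)}\sum_{i,j}E^\theta_{ij}\otimes E^\theta_{ji}$. Hence
$$t(a,b)=\sum_{\theta,\eta}\frac{|V|^2}{\theta(1)\eta(1)}\sum_{i,j,k,l}E^\theta_{ij}\,\hat a\,E^\eta_{kl}\,\hat b\hat a^{-1}E^\theta_{ji}\,\hat b^{-1}E^\eta_{lk}.$$
A term vanishes unless $\theta={}^a\eta$, $\eta={}^{ba^{-1}}\theta$ and $\theta={}^{b^{-1}}\eta$. This means that $\theta=\eta$ is fixed by $a$ and $b$. In that case write $\hat ae_\theta=P\tilde a$ and $\hat be_\theta=Q\tilde b$, where $P,Q\in\cR e_\theta$ and $\tilde a,\tilde b$ centralize $\cR$. The inner sum is then $\sum_{k,l}\operatorname{tr}(E_{kl}Q)Q^{-1}E_{lk}\,[\tilde a,\tilde b]=[\tilde a,\tilde b]$.

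Now choose preimages $a_i,b_i\in A$ of the entries of $\bar\rho$. We obtain
$$\prod_it(a_i,b_i)=\sum_\theta\big(|V|/\theta(1)\big)^{2g+2}\alpha_\theta(h_{\bar\rho})\,e_\theta.$$
Compare the coefficients of $1$, noting that the coefficient in $e_\theta$ is $\theta(1)^2/|V|$.
\end{proof}

\begin{defn}
We call $\rho$ \emph{admissible} if $a_i,b_i\in\rO_\ell(H_\rho)$ for all $i\ge1$. The set of admissible $\rho:\pi_{g+1}\to A$ is denoted by $\cT_g(A)$. For an $\ell$-small group $H$, a class $h\in H_2(H)$ is \emph{primitive} if its image generates the cyclic group $H_2(H/\rO_\ell(H))$.
\end{defn}

\begin{prop}\label{formula}
Assume that $g=0$, or that Dade's conjecture holds for all groups involved in $A$. Then
$$\sk(A,\alpha)(\ell^{2g})=\frac1{|A|}\sum_{\rho\in\cT_g(A)}\alpha(h_\rho).$$
\end{prop}

\begin{proof}
Denote the right hand side by $z_g(A,\alpha)$. The case $g=0$ is Lemma \ref{lifts} with $V=A$. In general we use induction on $|A|$.

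Suppose that $V=\rO_\ell(A)\ne1$. Then $\rho$ is admissible if and only if its image in $A/V$ is. By Lemma \ref{lifts},
$$z_g(A,\alpha)=\sum_{\theta\in\Irr(\cR)/A}\ell^{2gd(\theta)}z_g(A_\theta/V,\alpha_\theta),$$
and we conclude by induction and (\ref{clifford}).

Now let $\rO_\ell(A)=1$. By Dade's conjecture, $\sum_{C/A}(-1)^{|C|}\sk(A_C,\alpha)$ is a constant $\kappa$, since the blocks which are not non-central contribute only to the constant term. On the other hand,
$$\sum_{C/A}(-1)^{|C|}z_g(A_C,\alpha)=\frac1{|A|}\sum_{\rho\in\cT_g(A)}\alpha(h_\rho)\sum_{C\text{ fixed by }H_\rho}(-1)^{|C|}.$$
The inner sum vanishes if $\rO_\ell(H_\rho)\ne1$. So only tuples with $a_i=b_i=1$ for all $i\ge1$ contribute. The total is therefore independent of $g$, and it equals $\kappa$ by the case $g=0$. In the two alternating sums the terms with $C\ne\emptyset$ agree by induction, hence so do the terms with $C=\emptyset$.
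\end{proof}

\begin{lem}\label{small}
\begin{enumerate}[\rm(i)]
\item If $\rho$ is admissible, then $H_\rho$ is $\ell$-small and $h_\rho$ is primitive.
\item If $H$ is $\ell$-small and $h\in H_2(H)$ is primitive, then for all large $g$ there is $\rho\in\cT_g(H)$ with $(H_\rho,h_\rho)=(H,h)$.
\item Subgroups and quotients of $\ell$-small groups are $\ell$-small. Transfers and images of primitive classes are primitive.
\end{enumerate}
\end{lem}

\begin{proof}
An $\ell$-small group has the form $H=P\rtimes A$, with $P=\rO_\ell(H)$ and $A$ an abelian $\ell'$-group of rank at most $2$. The $\ell'$-part of $H_2(H)$ is $H_2(A)=\Lambda^2A$, and the $\ell$-part is the image of $H_2(P)$.

In (i), the group $H_\rho/\rO_\ell(H_\rho)$ is generated by the commuting images of $a_0,b_0$, and $h_\rho$ maps to $a_0\wedge b_0$.

For (ii), choose generators $a_0,b_0$ of $A$ such that $a_0\wedge b_0$ is the $\ell'$-part of $h$. By Hopf's formula, the $\ell$-part of $h$ is represented by a tuple of elements of $P$. Append this tuple, then the pairs $(x,1)$ for $x\in P$, and then any number of pairs $(1,1)$.

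In (iii) only the transfer needs comment. Up to conjugacy a subgroup is $P_1\rtimes A_1$ with $P_1\le P$ and $A_1\le A$. On $\ell'$-parts the transfer is $|P:P_1|$ times the transfer from $A$ to $A_1$. A generator of $H_2(A)$ is the image of the fundamental class under an epimorphism $\mathbb Z^2\to A$. Its transfer is the image of the fundamental class of the preimage of $A_1$, and so it generates $H_2(A_1)$.
\end{proof}

\section{Marks}\label{marks}

Throughout this section we assume the following.

\begin{hyp}\label{hyp}
The groups $Z\le N\le L$ are normal in $G$, and $W=L/N$ is an $\ell'$-group. We are given a $G$-stable block $c$ of $N$ lying over $\lambda$, and a $G$-stable block $e$ of $L$ covering $c$. Every element of $L$ acts on $\cO Nc$ as an inner automorphism. Finally, $X$ is a $G$-stable subposet of $\Delta(N)$.
\end{hyp}

\subsection{Clifford classes}
Let $\Omega$ be the set of $N$-orbits of pairs $(C,\psi)$, where $C$ is a chain in $X$, $\psi\in\Irr(N_C\mid\lambda)$ and $\bl(\psi)^N=c$. For the orbit $\omega$ of $(C,\psi)$ we put $|\omega|=|C|$ and $d(\omega)=d(\psi)$. Its stabilizer is $G_\omega=NG_{C,\psi}$. The centralizer $\cA_\omega$ of $N_C$ in $\K G_{C,\psi}e_\psi$ is a twisted group algebra of $G_\omega/N$. Let $E_\omega$ be its group of homogeneous units.

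Let $Q_C$ be the Sylow $\ell$-subgroup of the preimage of the largest term of $C$, with $Q_\emptyset=Z_\ell$. For $x\in\cO G$ let $x^C$ be its truncation to $C_G(Q_C)$. On $Q_C$-fixed elements this lifts the Brauer homomorphism. We write $c_C$ and $e_C$ for the central idempotents of $\cO N_C$ and $\cO L_C$ which are congruent to $c^C$ and $e^C$ modulo $\fm$.

\begin{lem}\label{classes}
For every $\omega\in\Omega$ we have $L\le G_\omega$, and there are classes $\alpha_\omega\in H^2(G_\omega/L,\K^\times)$ such that
\begin{equation}\label{delta}
\delta_X(G,e)=\sum_{\omega\in\Omega/G}(-1)^{|\omega|}y^{d(\omega)}\,\sk(G_\omega/L,\alpha_\omega).
\end{equation}
\end{lem}

\begin{proof}
Let $\cU_0$ be the group of homogeneous units of the $W$-graded algebra $(\cO Lc)^N$. If $g\in L$ and $x\in(\cO Nc)^\times$ induce the same automorphism, then $gx^{-1}\in\cU_0$. So $\cU_0$ is a central extension of $W$ by $Z(\cO Nc)^\times=\mu\times(1+J)$. Here $\mu$ is the group of roots of unity of $\ell'$-order, and $J$ is the radical of $Z(\cO Nc)$. As $1+J$ is uniquely divisible by $|W|$, there is a unique subgroup $\cU\ge\mu$ with $\cU_0=\cU\times(1+J)$. Its $\cO$-span $\cO\cU$ is a twisted group algebra of $W$, and $(\cO Lc)^N=Z(\cO Nc)\otimes\cO\cU$. Since $Z(\cO Nc)$ is local, $e$ is a primitive central idempotent of $\cO\cU$. Thus $\K\cU e$ is a matrix algebra of degree prime to $\ell$.

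Let $(C,\psi)\in\omega$. For $z\in\cU_0$ the element $z^Cc_C$ is a homogeneous unit of $(\cO L_Cc_C)^{N_C}$. Hence every coset of $N$ in $L$ meets $C_G(Q_C)$ and fixes $\omega$, and $z^Ce_\psi\in E_\omega$. The map $z\mapsto z^Ce_\psi$ is a homomorphism $\cU_0\to E_\omega/(1+\fm)$. It is trivial on $1+J$, because $\bl(\psi)^N=c$. As $1+\fm$ is uniquely divisible by $|W|$, its restriction to $\cU$ lifts uniquely to a homomorphism
$$\tau_\omega:\cU\to E_\omega$$
which is the identity on $\mu$. By uniqueness, $\tau_\omega$ commutes with conjugation by $G_{C,\psi}$. Extend it linearly.

The idempotents $\tau_\omega(e)$ and $e_Ce_\psi$ are central in $\tau_\omega(\cO\cU)$ and congruent modulo $\fm$, so they are equal. Hence there is exactly one $\psi^e\in\Irr(L_C\mid\psi)$ whose block induces to $e$, and $d(\psi^e)=d(\psi)$. The centralizer of $\tau_\omega(\cU)$ in $\cA_\omega\tau_\omega(e)$ is the twisted group algebra of $G_\omega/L$ which Clifford theory attaches to $\psi^e$. Let $\alpha_\omega$ be its class. The characters counted by $\sk(G_C,e)$ are those lying over some $\psi^e$, and (\ref{delta}) follows.
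\end{proof}

We shall need to compare two of these classes. Let $V_\omega$ be the $\K N$-module induced from a module affording $\psi$, graded by the $N$-conjugates of $C$. For $g\in G_\omega$, consider the linear maps $T:V_\omega\to V_\omega$ which permute the graded pieces as $g$ does and satisfy $T(xv)=gxg^{-1}T(v)$ for $x\in N$. They form a line $I_\omega(g)$. We have $I_\omega(ng)=nI_\omega(g)$ for $n\in N$. The component of $\cA_\omega$ of degree $gN$ is identified with $I_\omega(g)^{-1}$: for $g\in G_{C,\psi}$, an invertible $T$ restricts to a unit $t$ of $\K N_Ce_\psi$, and $gt^{-1}\in\cA_\omega$.

Let $L\le H\le G_\omega\cap G_{\omega'}$. The lines
$$\cL(g)=I_{\omega'}(g)\otimes I_\omega(g)^{-1}\qquad(g\in H)$$
depend only on $gN$, and their non-zero elements form a central extension of $H/N$. Over $W$ this extension has the section $z\mapsto\tau_\omega(z)\otimes\tau_{\omega'}(z)^{-1}$, whose image is a normal subgroup. Factoring it out gives a class $\beta(\omega,\omega')\in H^2(H/L,\K^\times)$. Over $H/N$, the pair $(\cA_\omega,\tau_\omega)$ arises from $(\cA_{\omega'},\tau_{\omega'})$ by twisting with this class. Therefore
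\begin{equation}\label{difference}
\alpha_\omega=\alpha_{\omega'}\,\beta(\omega,\omega')\quad\text{on }H/L.
\end{equation}

The section can be described as follows. Let $g\in L$ and $x\in(\cO Nc)^\times$ induce the same automorphism. Choose $n\in N$ with $ng\in C_G(Q_C)$. The action of $(nx)^C$ on the module affording $\psi$ defines an element of $I_\omega(ng)$, hence an element $T_\omega(g,x)\in I_\omega(g)$. Since $gx^{-1}=(ng)(nx)^{-1}\in\cU_0$, the section is the unique homomorphic one satisfying
\begin{equation}\label{section}
gN\mapsto T_{\omega'}(g,x)\otimes T_\omega(g,x)^{-1}\quad\text{modulo }1+\fm.
\end{equation}
In particular $\beta(\omega,\omega')$ depends only on the automorphisms of $N$ induced by $H$ and $L$, and not on $e$.

\subsection{Marks and alternating sums}
For $L\le H\le G$ we write $\bar H=H/L$. For $h\in H_2(\bar H)$ we define the \emph{mark}
$$\Phi(\bar H,h)=\sum_{\omega\in\Omega^H}(-1)^{|\omega|}y^{d(\omega)}\alpha_\omega(h)\in\K[y].$$

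Let $\beta\in H^2(\bar H,\K^\times)$. Realize it by a finite central extension of $\bar H$ together with a character of the kernel, and let $H^\beta$ be the fibre product of this extension with $H$ over $\bar H$. Then $H^\beta$ is a central extension of $H/Z$, and it satisfies Hypothesis \ref{hyp} with the same set $\Omega$ and with classes $\alpha_\omega\beta$. We again write $e$ for the corresponding block. Suppose that $g=0$, or that Dade's conjecture holds for all groups involved in $\bar H$. Then (\ref{delta}) and Proposition \ref{formula} give
\begin{equation}\label{expansion}
\delta_X(H^\beta,e)(\ell^{2g})=\frac1{|\bar H|}\sum_{\rho\in\cT_g(\bar H)}\beta(h_\rho)\,\Phi(H_\rho,h_\rho)(\ell^{2g}).
\end{equation}
This formula can be inverted.

\begin{lem}\label{inversion}
Assume that $g=0$, or that Dade's conjecture holds for all groups involved in $\bar H$. Suppose that $\delta_X(Y^\beta,e)(\ell^{2g})=0$ for all $L\le Y\le H$ and all $\beta\in H^2(\bar Y,\K^\times)$. Then $\Phi(\bar H,h_\rho)(\ell^{2g})=0$ for all $\rho\in\cT_g(\bar H)$ with $H_\rho=\bar H$.
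\end{lem}

\begin{proof}
Fix $\beta\in H^2(\bar H,\K^\times)$, and apply (\ref{expansion}) to all $Y$, with the restriction of $\beta$. By M\"obius inversion,
$$\sum_{h\in H_2(\bar H)}n(h)\,\beta(h)\,\Phi(\bar H,h)(\ell^{2g})=0,$$
where $n(h)$ is the number of admissible $\rho$ with $(H_\rho,h_\rho)=(\bar H,h)$. As $\beta$ runs over all characters of $H_2(\bar H)$, each product $n(h)\Phi(\bar H,h)(\ell^{2g})$ vanishes.
\end{proof}

\begin{prop}\label{vanish}
Assume that $G/Z$ is almost simple with socle $N/Z$, that $c$ is non-central, and that $X=\Delta(N)$. Let $\bar H$ be $\ell$-small, and suppose that Dade's conjecture holds for all groups involved in $H/Z$. Then $\Phi(\bar H,h)=0$ for every primitive class $h$.
\end{prop}

\begin{proof}
Each $Y^\beta$ is a central extension of the almost simple group $Y/Z$. So $\delta_N(Y^\beta,e)=\delta(Y^\beta,e)=0$ by Proposition \ref{relative}. By Lemmas \ref{inversion} and \ref{small}(ii), the polynomial $\Phi(\bar H,h)$ vanishes at $\ell^{2g}$ for all large $g$.
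\end{proof}

\section{The reduction to almost simple groups}\label{reduction}

In this section $(G,Z,\lambda,B)$ and $N$ are as in Theorem \ref{ER}, and $c$ is the block of $N$ covered by $B$. Write $N=N_1\cdots N_n$, where the $N_i/Z$ are the simple factors of $N/Z$. The $N_i$ commute with each other and are permuted transitively by $G$. We have $c=c_1\cdots c_n$ for blocks $c_i$ of $N_i$, and all $c_i$ are non-central.

\begin{lem}\label{unique}
There are $L$ and $e$ satisfying Hypothesis \ref{hyp}, such that $L$ normalizes every $N_i$ and $B$ is the only block of $G$ covering $e$.
\end{lem}

\begin{proof}
Let $G_0=\bigcap_iN_G(N_i)$. By Schreier's conjecture $G_0/N$ is solvable. Put $M_1/N=\rO_{\ell'}(G_0/N)$ and $M_2/M_1=\rO_\ell(G_0/M_1)$. Let $L$ consist of the elements of $M_1$ which act on $\cO Nc$ as inner automorphisms. Then $L\unlhd G$, and the block $e$ of $L$ covered by $B$ is $G$-stable. By \cite[\S3]{Da73} the block idempotents of $M_1$ covering $c$ lie in $\cO L$. So $e$ is also a block of $M_1$, and hence of $M_2$.

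Let $T$ be a defect group of $e$ as a block of $M_2$. Then $TM_1=M_2$, and $T\cap N$ is a defect group of $c$. In particular $T\cap N_i\not\le Z$ for all $i$, so $C_G(T)\le G_0$. The image of $C_G(T)$ in $G_0/M_1$ centralizes $M_2/M_1$. Therefore $C_G(T)\le M_2$ by the Hall--Higman lemma. Now $e$ is covered by a unique block of $G$, by \cite[(9.19), (9.20)]{Na98}.
\end{proof}

We fix such $L$ and $e$, and take $X=\Pi$. By Proposition \ref{relative} and Lemma \ref{shuffle} we have $\delta(G,B)=\delta_\Pi(G,e)$. Dade's conjecture holds for all groups involved in $G/L$, so (\ref{expansion}) and Lemma \ref{small}(i) show:
\begin{equation}\label{key}
\Phi(\bar H,h)\ne0\ \text{ for some $\ell$-small $\bar H\le G/L$ and some primitive $h$.}
\end{equation}

\begin{prop}\label{factor}
We have $n=1$.
\end{prop}

\begin{proof}
Suppose that $n\ge2$, and let $(\bar H,h)$ be as in (\ref{key}). Then $H$ fixes some $\omega^0\in\Omega$. We first factorize the mark, and then show that each factor vanishes.

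\emph{Step 1.} Let $\Omega_i$ be the set defined by $N_i$, $c_i$ and $\Delta(N_i)$. An element $\omega\in\Omega$ consists of elements $\omega_i\in\Omega_i$ and a pattern. It is fixed by $H$ if and only if $H$ permutes the $\omega_i$ and fixes the pattern. Assume this. We have $d(\omega)=\sum_id(\omega_i)$ and $V_\omega=\bigotimes_iV_{\omega_i}$. So $I_\omega(g)$ is the tensor product over $i$ of the lines of intertwiners $V_{\omega_i}\to V_{\omega_{g(i)}}$, and similarly for $\omega^0$. Hence, for the pair $(\omega,\omega^0)$,
$$\cL(g)=\bigotimes_i\cL_i(g),$$
where $\cL_i(g)$ is the quotient of the $i$-th line for $\omega^0$ by the $i$-th line for $\omega$. The line $\cL_i(g)$ depends only on the isomorphism $N_i\to N_{g(i)}$ induced by $g$, modulo inner automorphisms. Indeed, an element of $N_{g(i)}$ identifies the lines before and after the change, and the scalar by which an element of $Z$ acts cancels in the quotient. Under composition, the $\cL_i(g)$ form a central extension of the groupoid given by the action of $H/N$ on $\{1,\dots,n\}$.

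The section over $W$ factorizes as well. For $g\in L$ we have $\cO Ncg\cong\cO Nc$ as $N$-$N$-bimodules. As an $N_i$-$N_i$-bimodule, $\cO Nc$ is a direct sum of copies of $\cO N_ic_i$. By the Krull--Schmidt theorem, $g$ acts on $\cO N_ic_i$ as conjugation by a unit $x_i$. So we may take $x=x_1\cdots x_n$ in (\ref{section}). For a chain $C$ in $\Pi$ we have $C_N(Q_C)=\prod_iC_{N_i}(Q_{C_i})$. Thus truncation respects this product, and $T_\omega(g,x)=\bigotimes_iT_{\omega_i}(g,x_i)$.

For each $i$, formula (\ref{section}) with $x_i$ in place of $x$ is a homomorphism modulo $1+\fm$. It lifts uniquely to a section of the lines $\cL_i(g)$ over $W$. By uniqueness these sections are permuted by the groupoid, and their tensor product is the section of $\cL$. So the extension of the groupoid descends to $\bar H$.

From now on let $i$ run over representatives of the $H$-orbits. Put $H_i=N_H(N_i)$ and $m_i=|H:H_i|$. The lines $\cL_i(g)$ with $g\in H_i$ define a class $\beta_i(\omega_i,\omega_i^0)\in H^2(\bar H_i,\K^\times)$. Choosing a transversal of $\bar H_i$ in $\bar H$, we see that the tensor product of the lines over the orbit of $i$ has the cocycle which defines the corestriction of this class. Hence
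$$\beta(\omega,\omega^0)=\prod_i\cores_{\bar H_i}^{\bar H}\beta_i(\omega_i,\omega_i^0).$$
Let $h_i\in H_2(\bar H_i)$ be the transfer of $h$. Using (\ref{difference}), and summing over the patterns with Lemma \ref{shuffle}, we get
$$\Phi(\bar H,h)=\alpha_{\omega^0}(h)\prod_i\Phi_i(y^{m_i}),$$
where
$$\Phi_i(y)=\sum_{\omega_i\in\Omega_i^{H_i}}(-1)^{|\omega_i|}y^{d(\omega_i)}\beta_i(\omega_i,\omega_i^0)(h_i).$$

\emph{Step 2.} We realize $\Phi_i$ as a mark for an almost simple group. Put $M=N_i$, and let $\Gamma$ be the image of $H_i$ in $\Aut(M)$. Let $(C,\psi)\in\omega_i^0$, and let $R:M_C\to\GL(V)$ afford $\psi$. Since $H_i$ fixes $\omega_i^0$, we have $\Gamma=\operatorname{Inn}(M)\Gamma_{C,\psi}$.

Let $E$ be the finite group of pairs $(\gamma,T)\in\Gamma_{C,\psi}\times\GL(V)$ such that $(\det T)^{|M|}=1$ and $TR(x)T^{-1}=R(\gamma(x))$ for all $x\in M_C$. Write $\gamma_x$ for conjugation by $x$. As $\lambda$ is faithful, $\iota(x)=(\gamma_x,R(x))$ embeds $M_C$ as a normal subgroup of $E$. Put
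$$G^*=(M\rtimes E)/\{(x^{-1},\iota(x))\mid x\in M_C\}.$$
This group contains $M$ and $E$. The scalar matrices form a central subgroup $Z^*\ge Z$, with a tautological character extending $\lambda$, and $G^*/Z^*\cong\Gamma$. The group $\Gamma$ is almost simple and involved in $G/Z$. It is smaller than $G/Z$, because $n\ge2$.

Let $N^*=MZ^*$, and let $L^*/Z^*$ be the image of $L$ in $\Gamma$. The block $c_i$ determines a non-central $G^*$-stable block $c^*$ of $N^*$, on which $L^*$ acts by inner automorphisms by Step 1. The set $\Omega$ defined by $N^*$, $c^*$ and $\Delta(N^*)$ is $\Omega_i$.

By construction $\psi$ extends to $G^*_{C,\psi}=E$. So the extension $E_{\omega_i^0}$ of $G^*/N^*$ splits. Composing $\tau_{\omega_i^0}$ with a projection onto $\K^\times$, we obtain a $G^*$-invariant linear character of the algebra $\K\cU$ attached to $L^*$ and $c^*$. It gives a $G^*$-stable block $e^*$ of $L^*$ covering $c^*$. Thus Hypothesis \ref{hyp} holds for $G^*$.

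The group $G^*/L^*$ is a quotient of $\bar H_i$. By Lemma \ref{small}(iii) it is $\ell$-small, and the image $h^*$ of $h_i$ is primitive. The class $\beta(\omega_i,\omega_i^0)$ for $G^*$ is defined by the same lines and the same section as $\beta_i(\omega_i,\omega_i^0)$, so it inflates to the latter. By (\ref{difference}), $\Phi_i$ is a non-zero scalar multiple of the mark $\Phi(G^*/L^*,h^*)$ for $G^*$. This mark vanishes by Proposition \ref{vanish}, contradicting (\ref{key}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
It suffices to prove the second assertion, so we are in the situation above. By Proposition \ref{factor} the group $G/Z$ is almost simple, and $\Pi=\Delta(N)$. Let $\bar H$ be as in (\ref{key}). If $H<G$, then Proposition \ref{vanish} gives a contradiction. So $G/L=\bar H$ is $\ell$-small, and $L/N$ is the required normal $\ell'$-subgroup.
\end{proof}

\section{Composition factors with abelian Sylow subgroups}\label{sec:abelian}

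\begin{proof}[Proof of Theorem \ref{abelian}]
The hypothesis passes to sections. So we may take a minimal counterexample and use the notation of Section \ref{reduction}. By Theorem \ref{main}, the group $S=N/Z$ is simple and $G/L$ is $\ell$-small. By (\ref{key}) and Proposition \ref{vanish}, there is a primitive class $h$ with $\Phi(G/L,h)\ne0$.

We use \cite[Thm.~2.5.12 and \S6.1]{GLS98}. A prime $\ell\ge5$ divides the order of the Schur multiplier of $S$, or of its group of outer diagonal automorphisms, only if $S=\PSL_m(\eta q)$ with $\eta=\pm1$ and $\ell\mid\gcd(m,q-\eta)$. These groups have non-abelian Sylow $\ell$-subgroups. Hence the Schur multiplier of $S$ is an $\ell'$-group, and $\Out(S)$ has a normal $\ell$-complement with cyclic quotient.

It follows that $H^2(Y/Z,\K^\times)$ is an $\ell'$-group for all $N\le Y\le G$. All our data depend only on the twisted group algebra of $G/Z$ defined by $\lambda$. So we may assume that $Z$ is an $\ell'$-group, and likewise for the central subgroups of the groups $Y^\beta$.

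It also follows that $G/L=P\times A$, where $P$ is a cyclic $\ell$-group and $A$ is an abelian $\ell'$-group of rank at most $2$. Thus $h=h_\rho$ for some pair $\rho\in\cT_0(G/L)$ generating $G/L$.

The blockwise Alperin weight conjecture holds for all finite groups \cite{OAI26}. By Kn\"orr and Robinson \cite{KR89}, this gives $\delta(Y^\beta,e)(1)=0$ for all $Y$ and $\beta$. Hence $\delta_N(Y^\beta,e)(1)=0$ by Proposition \ref{relative}. Lemma \ref{inversion} with $g=0$ yields $\Phi(G/L,h)(1)=0$.

Finally, $c$ has an abelian defect group $T$. So every block of a group $N_C$ inducing to $c$ has abelian defect groups of order $|T|$. All its characters have height zero by Kessar and Malle \cite[Thm.~1.1]{KM13}. Therefore $d(\omega)$ is the same for all $\omega\in\Omega$, and $\Phi(G/L,h)$ is a monomial. Since it vanishes at $1$, it is zero. This is a contradiction.
\end{proof}

By Theorem \ref{owc}(ii), Robinson's formula $\sk(G,B)=\sm(G,B)$ also holds for all blocks of these groups.

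\section{Two congruence criteria}\label{congruences}

\begin{proof}[Proof of Theorem \ref{modr}]
Suppose that there is a counterexample $(G,Z,\lambda,B)$, and put $f=\delta(G,B)$. Choose it so that the largest power $r^j$ dividing $f$ is as small as possible. By hypothesis $j\ge1$.

Let $N$ be the central product of $r$ copies of $G$ over $Z$. Let $\hat G$ be its semidirect product with a cyclic group of order $r$ permuting the factors, and let $c$ be the product of the copies of $B$. As $r\ne\ell$, we have $\Delta(\hat G)=\Delta(N)$. Apply (\ref{delta}) to $\hat G$ with $L=N$, $e=c$ and $X=\Pi$. By Lemma \ref{shuffle}, the sum of $(-1)^{|\omega|}y^{d(\omega)}$ over all $\omega$ is $f(y)^r$, and the sum over the $\hat G$-fixed $\omega$ is $f(y^r)$. For a fixed $\omega$ we have $\sk(\hat G/N,\alpha_\omega)=r$. Hence
$$\delta(\hat G,c)=\frac{f(y)^r-f(y^r)}r+rf(y^r).$$
Since $jr-1\ge j$, this is congruent to $-f(y^r)/r$ modulo $r^j$, so it is not divisible by $r^j$. Thus $r^j\nmid\delta(\hat G,\hat B)$ for some block $\hat B$ covering $c$. This block is non-central, which contradicts the choice of $j$.
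\end{proof}

\begin{proof}[Proof of Theorem \ref{surface}]
Write $\sk(H)=\sum_{\chi\in\Irr(H)}y^{d(\chi)}$. With $\mu$ the M\"obius function of the subgroup lattice, put
$$F_A(y)=\sum_{H\le A}\mu(H,A)\,|H|\,\sk(H).$$
We have $|\Hom(\pi_{g+1},H)|=|H|\sum_\chi(|H|/\chi(1))^{2g}$, by Lemma \ref{lifts}. So for $s$ and $g$ as in property $(\mathrm S_\ell)$, the number of epimorphisms $\pi_{g+1}\to A$ is congruent to $F_A(\ell^{2g})$ modulo $s$.

In (i), Proposition \ref{formula} shows that $F_A(\ell^{2g})$ is the number of admissible epimorphisms. There are none, by Lemma \ref{small}(i).

For (ii), we first show that property $(\mathrm S_\ell)$ implies $F_A=0$. Let $m$ be an odd prime not dividing $\ell|A|$. By Kummer theory and Chebotarev's theorem, there are infinitely many primes $s\equiv1\pmod m$ such that every prime $r\ne\ell$ dividing $|A|$ is an $m$-th power modulo $s$, while $\ell$ is not. Put $2g=(s-1)/m$. Then $r^{2g}\equiv1\pmod s$ for these $r$, and $\ell^{2g}$ has order $m$ modulo $s$. So $F_A$ and the $m$-th cyclotomic polynomial have a common root modulo infinitely many primes. Hence the latter divides $F_A$. This holds for infinitely many $m$, so $F_A=0$.

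Now
$$\sum_B\delta(G,B)=\sum_{C/G}(-1)^{|C|}\sk(G_C)=\frac1{|G|}\sum_{A\le G}F_A(y)\sum_{C\text{ fixed by }A}(-1)^{|C|}.$$
Only $\ell$-small subgroups $A$ with $\rO_\ell(A)=1$ contribute. These are $\ell'$-groups, for which $F_A$ is constant.
\end{proof}

\end{document}
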